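\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}

\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathcal{C}(n,k)}
\newcommand{\pres}{\langle A_n\mid R\rangle}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\title{Sharp thresholds for Property (T) in density-type models of random groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the sharp threshold for Property (T) in the $k$-angular model of random groups is $(\lfloor k/2\rfloor+1)/2k$ for every $k\not\equiv1\pmod 4$. In particular it is $3/8$ in the square model. For $k\equiv 1\pmod 4$ we locate the transition in an interval of length $3/10k$. We also prove that random groups in the Gromov density model have Property (T) at the critical density $1/4$, and even with fewer relators by a factor of order the relator length.
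\end{abstract}

\section{Introduction}
\subsection{Thresholds for Property (T)}

Let $n\geq2$, $k\geq3$ and $0<d<1$. Write $A_n=\{a_1,\dots,a_n\}$, and let $\C$ be the set of cyclically reduced words of length $k$ over $A_n$. We write $\Gamma\sim\Gamma(n,k,d)$ if $\Gamma=\pres$, where $R$ is uniformly distributed among the subsets of $\C$ of size $\lfloor(2n-1)^{kd}\rfloor$. Two limits are studied. In the \emph{density model} of Gromov \cite{Gro}, $n$ is fixed and $k\to\infty$. In the \emph{$k$-angular model} \cite{ARD}, $k$ is fixed and $n\to\infty$. In both, the group is infinite and hyperbolic with probability tending to $1$ when $d<1/2$.

We begin with the $k$-angular model. The threshold for Property (T) is known to be $1/3$ when $k=3$ \cite{Zuk,KK} and when $k=6$ \cite{OdrBent}. Montee \cite{MonT} proved Property (T) for $d>1/3$ whenever $3$ divides $k$, and Ashcroft \cite{Ash} proved it for $d>\lceil k/3\rceil/k$ whenever $k\geq8$. For $k=4$, Property (T) fails below $3/8$ by work of Odrzyg\'o\'zd\'z \cite{OdrBent}, and Orlef--Odrzyg\'o\'zd\'z \cite{OO} recently showed that it holds above $5/12$. For general $k$, the preprint \cite{AshQ} gives failure below $\lfloor k/2\rfloor/2k$. To our knowledge these bounds meet only for $k=3,6$. Let
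$$d_k^-=\frac{\lfloor k/2\rfloor+1}{2k},\qquad
d_k^+=\begin{cases}d_k^-&\text{if }k\not\equiv1\pmod4,\\[2pt]
d_k^-+\dfrac{3}{10k}&\text{if }k\equiv1\pmod 4.\end{cases}$$

\begin{theoremalph}\label{thm:A}
Fix $k\geq3$ and $0<d<1$, and let $\Gamma_n\sim\Gamma(n,k,d)$. The following hold with probability tending to $1$ as $n\to\infty$.
\begin{enumerate}[label=$\roman*)$]
\item If $d>d_k^+$, then $\Gamma_n$ has Property (T).
\item If $d<d_k^-$, then $\Gamma_n$ acts with unbounded orbits on a CAT(0) cube complex, and does not have Property (T).
\end{enumerate}
Thus for $k\not\equiv1\pmod4$ the sharp threshold is $(\lfloor k/2\rfloor+1)/2k$.
\end{theoremalph}

Part $i)$ improves the known bound for every $k\neq3,6$, and part $ii)$ does so for every $k\neq3,4,6$. The first values are as follows.
$$\renewcommand{\arraystretch}{1.3}
\begin{array}{c|cccccccccc}
k&3&4&5&6&7&8&9&10&11&12\\\hline
d_k^-&\frac13&\frac38&\frac3{10}&\frac13&\frac27&\frac5{16}&\frac5{18}&\frac3{10}&\frac3{11}&\frac7{24}\\
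d_k^+&\frac13&\frac38&\frac9{25}&\frac13&\frac27&\frac5{16}&\frac{14}{45}&\frac3{10}&\frac3{11}&\frac7{24}
\end{array}$$
Note that $d_k^-$ is the density at which two relators start to share a subword of length greater than $k/2$. For $k\equiv1\pmod4$ we have not been able to determine the threshold: the range $d_k^-\leq d\leq d_k^+$ remains open.

We turn to the density model. Here Property (T) was proved for $d>1/3$ by \.Zuk and Kotowski--Kotowski \cite{Zuk,KK} when $3$ divides $k$, and by Ashcroft \cite{Ash} for all $k$. Oppenheim \cite{Opp} recently lowered the bound to $d>1/4$, and left the density $d=1/4$ open. In the other direction, the bounds $1/5$, $5/24$ and $3/14$ of \cite{OW,MP,MonC} were followed by the bound $1/4$ in \cite{AshQ}. We settle the critical density.

\begin{theoremalph}\label{thm:B}
Fix $n\geq2$. There is a constant $C=C(n)$ such that the following hold with probability tending to $1$ as $k\to\infty$.
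\begin{enumerate}[label=$\roman*)$]
\item If $R$ is a uniformly random subset of $\C$ of a given size at least $C(2n-1)^{k/4}/k$, then $\pres$ has Property (T). In particular, $\Gamma_k\sim\Gamma(n,k,d)$ has Property (T) for every $d\geq1/4$.
\item If $d<1/4$, then $\Gamma_k\sim\Gamma(n,k,d)$ acts with unbounded orbits on a CAT(0) cube complex, and does not have Property (T).
\end{enumerate}
\end{theoremalph}

The statement of Theorem \ref{thm:B} $ii)$ is due to Ashcroft \cite{AshQ}. We include it because our proof of Theorem \ref{thm:A} $ii)$, which uses a different method, gives it at little extra cost. We were not able to verify the separation lemma on which \cite{AshQ} rests, and nothing below depends on that paper.

Let us describe the proofs. As in \cite{Opp}, we test a harmonic cocycle against the graphs formed by adjacent subwords of length about $k/4$. Expansion makes nearby edges of a relator orthogonal on average, and for $k\equiv2,3\pmod4$ this is already a contradiction. For the other values of $k$ we apply it to two or five relators that share a long subword, and contradict Bessel's inequality. Configurations of several relators were used, in a different way, in \cite{OO}. At the critical density we gain a factor of $k$ by observing that the contributions of the cyclic shifts of a relator form a martingale.

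To obstruct Property (T) we build walls in the Cayley complex, following Ollivier--Wise \cite{OW}. Their walls join antipodal points of each face, and can return to a face they have already crossed. In \cite{MP,MonC,OdrBent} this is repaired by bending the walls inside certain small subcomplexes. Our new observation is that the faces carry a natural partial order, in which everything that can lead a wall back to $F$ precedes $F$. One rule then bends all the walls, by induction along this order.

\subsection{Outline and notation}
Section \ref{sec:T} gives two deterministic criteria for Property (T), and Section \ref{sec:walls} gives one for its failure. Section \ref{sec:random} contains the probabilistic estimates, which are assembled in Section \ref{sec:proofs}.

Throughout, $R\subseteq\C$, and
$$S=A_n\sqcup A_n^{-1},\qquad \nu=2n,\qquad q=2n-1,\qquad h=\lfloor k/2\rfloor+1.$$
The letters of a relator $r$ are $r(1),\dots,r(k)$, with indices read modulo $k$. We write a.a.s.\ for `with probability tending to $1$', in the limit under discussion. We use freely that Property (T) passes to quotients.

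\section{Two criteria for Property (T)}\label{sec:T}

A \emph{cocycle} for an orthogonal representation $\pi$ of $\Gamma$ on a real Hilbert space $\mathcal H$ is a map $b:\Gamma\to\mathcal H$ with $b(gg')=b(g)+\pi(g)b(g')$. We use the harmonic form of a theorem of Shalom, as in \cite{Opp}.

\begin{theorem*}[\cite{Sha}]
If $\Gamma=\pres$ does not have Property (T), then some orthogonal representation of $\Gamma$ has a non-zero cocycle $b$ with $\sum_{s\in S}b(s)=0$.
\end{theorem*}

We always scale such a cocycle so that
\begin{equation}\label{eq:harm}
\sum_{s\in S}b(s)=0,\qquad \sum_{s\in S}\|b(s)\|^2=\nu.
\end{equation}

\subsection{A criterion for short relators}
Define integers $j,t,m$ from $k$ by the following table.
$$\begin{array}{c|c|c|c}
k&t&m&kd_k^+\\\hline
4j-2\text{ or }4j-1&1&k&j\\
4j&2&j+1&j+1/2\\
4j+1&5&j+1&j+4/5
\end{array}$$
In each case $kd_k^+<m$, and
\begin{equation}\label{eq:dim}
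D>kd_k^+\iff tD-(t-1)m>j.
\end{equation}
Let $\Theta$ be the graph made of $t$ directed cycles $e^i_1\cdots e^i_k$, for $1\leq i\leq t$, which share their first $m$ edges and are otherwise disjoint. A \emph{labelling} of $\Theta$ assigns a letter of $S$ to each directed edge. The inverse letter is read in the opposite direction.

\begin{definition}
Let $\mathcal F$ be a set of labellings of $\Theta$, in each of which all $t$ cycles read elements of $R$. We call $\mathcal F$ \emph{$\eps$-balanced} if there is $\mu>0$ such that the following hold.
\begin{enumerate}[label=$\roman*)$]
\item Each edge receives each letter in between $(1-\eps)\mu/\nu$ and $(1+\eps)\mu/\nu$ of the labellings.
\item Take two edge-disjoint simple paths starting at the same vertex, of lengths $m_1,m_2\in\{1,\dots,j\}$. For $u\in S^{m_1}$ and $u'\in S^{m_2}$, let $M(u,u')$ be the number of labellings in which they read $u$ and $u'$. Then, with $J$ the all-ones matrix and in operator norm,
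$$\|M-\mu\nu^{-m_1-m_2}J\|\leq\eps\mu\nu^{-(m_1+m_2)/2}.$$
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:short}
For each $k\geq3$ there is $\eps>0$ such that $\Gamma=\pres$ has Property (T) whenever an $\eps$-balanced set exists.
\end{lemma}
\begin{proof}
Suppose that $\Gamma$ does not have Property (T), and take $b$ as in \eqref{eq:harm}. Implied constants will depend only on $k$. The $t$ cycles generate $\pi_1(\Theta)$, so each $\omega\in\mathcal F$ gives a label-preserving map $f_\omega$ from $\Theta$ to the Cayley graph of $\Gamma$. For an edge $e$ directed from $x$ to $y$, define $v_e\in\bigoplus_{\omega\in\mathcal F}\mathcal H$ by
$$v_e(\omega)=\mu^{-1/2}\big(b(f_\omega(y))-b(f_\omega(x))\big)=\mu^{-1/2}\pi(f_\omega(x))\,b(\omega(e)).$$
Write $v^i_s$ for the vector of $e^i_s$. Then $\sum_sv^i_s=0$ for each $i$, and $\|v_e\|^2=1+O(\eps)$ by $i)$. We claim that
\begin{equation}\label{eq:orth}
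|\ip{v_e}{v_{e'}}|\leq\eps\quad\text{if $e\neq e'$ are the end edges of a simple path of length}\leq2j.
\end{equation}
Split the path at a vertex into paths of lengths $m_1,m_2\in\{1,\dots,j\}$, directed away from that vertex. For a word $u=s_1\cdots s_l$ put $\phi(u)=\pi(s_1\cdots s_{l-1})b(s_l)$. Then
$$\ip{v_e}{v_{e'}}=\pm\mu^{-1}\sum_{u,u'}M(u,u')\ip{\phi(u)}{\phi(u')}.$$
By \eqref{eq:harm}, $\sum_{u\in S^l}\phi(u)=0$ and $\sum_{u\in S^l}\|\phi(u)\|^2=\nu^l$. So we may subtract any multiple of $J$ from $M$, and \eqref{eq:orth} follows from $ii)$.

\emph{Case $k=4j-2$ or $4j-1$.} Now \eqref{eq:orth} applies to every pair of edges of the cycle. Hence $0=\|\sum_sv^1_s\|^2=k+O(\eps)$, which is absurd for small $\eps$.

\emph{Case $k=4j$.} Pair $v^i_1$ with $\sum_sv^i_s=0$. By \eqref{eq:orth}, we get $\ip{v^i_1}{v^i_{2j+1}}=-1+O(\eps)$.

\emph{Case $k=4j+1$.} Fix $i$ and let $c_s=\ip{v^i_s}{v^i_{s+2j}}$. Pairing $v^i_s$ with the sum gives $c_s+c_{s-2j}=-1+O(\eps)$ for all $s\in\mathbb Z/k$. Since $k$ is odd,
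$$2c_1=\sum_{p=0}^{k-1}(-1)^p\big(c_{1-2jp}+c_{1-2j(p+1)}\big)=-1+O(\eps).$$

In the last two cases, then, the vector $v=v^1_1=\dots=v^t_1$ satisfies $\ip{v}{v^i_{2j+1}}=-c+O(\eps)$ for all $i$, where $(t,c)$ is $(2,1)$ or $(5,1/2)$. The cycles separate after their $(j+1)$-st edge. So for $i\neq i'$ the edges $e^i_{2j+1}$ and $e^{i'}_{2j+1}$ are the ends of a simple path of length $2j$, and \eqref{eq:orth} applies to them. Therefore
$$0\leq\Big\|v+c\sum_{i=1}^tv^i_{2j+1}\Big\|^2=1-tc^2+O(\eps).$$
As $tc^2\geq5/4$, this is absurd for small $\eps$.
\end{proof}

\subsection{A criterion for long relators}
Let $k\geq16$ and $r_1,\dots,r_\rho\in R$, with repetitions allowed. Let $1\leq i\leq k/2$ and $l=\lceil i/2\rceil$. Given $p\leq\rho$ and $s\in\mathbb Z/k$, write $z_0\cdots z_{i+1}=r_p(s-1)\cdots r_p(s+i)$, and put
$$u_{p,s}=z_0\cdots z_l,\qquad u'_{p,s}=z_l\cdots z_{i+1}.$$
These reduced words have lengths between $2$ and $i/2+2$. For a function $y$ on the reduced words of a given length, let $Py$ be $y$ minus its average over the $q$ possible last letters, the other letters being fixed. Define
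$$\sigma_i=\max_{x,y}\ \frac1{\rho k}\sum_{p,s}x(u_{p,s})\,(Py)(u'_{p,s}),$$
where $x$ and $y$ range over $\{\pm1\}$-valued functions on the reduced words of the appropriate lengths.

\begin{lemma}\label{lem:long}
Suppose that each reduced word of length two equals $r_p(s-1)r_p(s)$ for at least $\rho k/(4nq)$ pairs $(p,s)$, and that $\sum_{i\leq k/2}\sigma_i\leq1/(20n)$. Then $\Gamma=\pres$ has Property (T).
\end{lemma}
\begin{proof}
Otherwise take $b$ as in \eqref{eq:harm}. For a reduced word $zz'$ of length two put $\beta(z,z')=b(z')+b(z^{-1})/q$. By \eqref{eq:harm}, the mean of $b(z')$ over $z'\neq z^{-1}$ is $-b(z^{-1})/q$. So $\beta(z,z')$ has mean zero over $z'\neq z^{-1}$, and $\|\beta\|^2$ has mean $1-q^{-2}\geq8/9$ over all $2nq$ reduced words of length two. Since $\|b(z)\|=\|b(z^{-1})\|$, we have $\|b(z)\|^2\leq n$, and so $\|\beta\|^2\leq2n$.

Let $g_{p,s}=r_p(1)\cdots r_p(s)\in\Gamma$ and $v_{p,s}=b(g_{p,s})-b(g_{p,s-1})$, for $s\in\mathbb Z/k$. Put
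$$w_{p,s}=v_{p,s}-v_{p,s-1}/q=\pi(g_{p,s-1})\,\beta(r_p(s-1),r_p(s)).$$
Then $\sum_sw_{p,s}=0$. So the numbers $c_i=\frac1{\rho k}\sum_{p,s}\ip{w_{p,s}}{w_{p,s+i}}$ satisfy $\sum_{i=0}^{k-1}c_i=0$ and $c_i=c_{k-i}$. The first hypothesis gives $c_0\geq4/9$.

For $1\leq i\leq k/2$ we have $\ip{w_{p,s}}{w_{p,s+i}}=\ip{\phi(u_{p,s})}{\phi'(u'_{p,s})}$, where
$$\phi(z_0\cdots z_l)=\pi(z_1\cdots z_{l-1})^{-1}\beta(z_0,z_1),\qquad \phi'(z_l\cdots z_{i+1})=\pi(z_l\cdots z_i)\beta(z_i,z_{i+1}).$$
Note that $P\phi'=\phi'$. Grothendieck's inequality \cite{Pis} says that replacing signs by vectors in the unit ball of a Hilbert space increases the maximum of a real bilinear form by a factor of at most $2$. Applying it to the form defining $\sigma_i$ gives $|c_i|\leq4n\sigma_i$. Hence $4/9\leq c_0\leq8n\sum_i\sigma_i\leq2/5$, a contradiction.
\end{proof}

Grothendieck's inequality is used here as a substitute for spectral bounds on sparse random matrices, as in \cite{GV}.

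\section{A criterion for the failure of Property (T)}\label{sec:walls}

Let $X$ be the Cayley complex of $\Gamma=\pres$. It has one face for each element of $\Gamma\times R$, so $\Gamma$ permutes the faces freely. Let $\gamma$ be the bi-infinite edge path through $1$ that reads the powers of $a_1$. For a finite set $Z$ of faces, let $\deg e$ be the number of times the edge $e$ occurs in the boundaries of faces of $Z$. For a subpath $\alpha$ of $\gamma$, put
$$\kappa(Z,\alpha)=\sum_{e\,:\,\deg e\geq1}(\deg e-1)+\#\{e\text{ in }\alpha:\deg e\geq1\}.$$

\begin{theorem}\label{thm:walls}
For each $0<\theta<1$ there is $N=N(\theta)$ with the following property. Suppose that
\begin{enumerate}[label=\textup{(W\arabic*)}]
\item the boundary of each face of $X$ is an embedded cycle, and each edge loop of length $\ell$ bounds a van Kampen diagram with at most $\ell/(\theta k)$ faces;
\item $2\kappa(Z,\alpha)\leq(h-\theta k)|Z|$ whenever $|Z|\leq N$ and $\alpha$ has at most $Nk$ edges.
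\end{enumerate}
Then $\Gamma$ acts with unbounded orbits on a CAT(0) cube complex, and does not have Property (T).
\end{theorem}

We assume (W1) and (W2) for the rest of this section. We take $N=\lceil B(1+3/\theta)\rceil$, where $B\geq1$ depends only on $\theta$ and is chosen in Section \ref{sec:end}. By (W1), a mod $2$ cycle with $\ell$ edges is the sum of the boundaries of at most $\ell/(\theta k)$ faces.

\subsection{Supported sets of faces}

\begin{definition}
A set $Z$ of faces is \emph{supported by} a set $E$ of edges if every $F\in Z$ has at least $h$ edges that lie in $E$ or in another face of $Z$.
\end{definition}

A union of sets supported by $E$ is supported by $E$. We identify a path with the set of its edges.

\begin{lemma}\label{lem:support}
Let $\alpha$ be a subpath of $\gamma$ with at most $Nk$ edges, possibly trivial. If $|Z|\leq N$ and $Z$ is supported by $E\cup\alpha$, then $|Z|\leq|E|/(\theta k)$.
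\end{lemma}
\begin{proof}
Since $\deg e\leq2(\deg e-1)$ when $\deg e\geq2$, we have
$$h|Z|\leq\sum_{\deg e\geq2}\deg e+\#\{e\in E\cup\alpha:\deg e=1\}\leq2\kappa(Z,\alpha)+|E|.$$
Now apply (W2).
\end{proof}

For a face $F$, consider all sets of at most $N$ faces that do not contain $F$ and are supported by $\partial F$. Let $Z_F$ be their union. Each of these sets has at most $1/\theta$ elements by Lemma \ref{lem:support}. As $2/\theta\leq N$, the union of two of them is another. Hence $Z_F$ is supported by $\partial F$ and $|Z_F|\leq1/\theta$. The next lemma provides the order mentioned in the introduction.

\begin{lemma}\label{lem:order}
If $G\in Z_F$, then $|Z_G|<|Z_F|$.
\end{lemma}
\begin{proof}
Let $U=Z_F\cup Z_G$, so that $|U|\leq N$. Since $G\in U\setminus Z_G$, each face of $Z_G$ has $h$ edges in other faces of $U$. If $F\in U$, the same is true of each face of $Z_F$. Then $U$ is non-empty and supported by the empty set, contradicting Lemma \ref{lem:support}. So $F\notin U$. As $U$ is supported by $\partial F$, we get $U\subseteq Z_F$. Thus $Z_G\subseteq Z_F\setminus\{G\}$.
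\end{proof}

\subsection{Construction of the walls}
Place two \emph{marks} on each edge, dividing it into three equal \emph{segments}. We join certain pairs of marks of $\partial F$ by \emph{chords of $F$}, by induction on $|Z_F|$.

By Lemma \ref{lem:order}, the chords of the faces of $Z_F$ are already defined. Call two marks of $\partial F$ \emph{$F$-equivalent} if they are equal or are connected by a sequence of such chords. In each equivalence class of odd size choose one mark, called a \emph{terminal} of $F$. There are $2k$ marks on $\partial F$, so the number of terminals is some even number $2\tau\leq2k$. Number the terminals cyclically, and join the $i$-th to the $(i+\tau)$-th by a chord. We make the choices for one face in each $\Gamma$-orbit and translate them, so that the construction is equivariant.

The endpoints of a chord of $F$ cut $\partial F$ into two arcs, the \emph{sides} of the chord.

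\begin{lemma}\label{lem:side}
Let $\sigma$ be a side of a chord of $F$. At least $h$ edges of $F$ contain a segment of $\sigma$ or lie in a face of $Z_F$.
\end{lemma}
\begin{proof}
Suppose that an edge of $F$ does neither. Each of its two marks is alone in its class, and so is a terminal. Both lie in the interior of the other side, which contains $\tau-1\leq k-1$ terminals. So there are at most $\lfloor(k-1)/2\rfloor=k-h$ such edges.
\end{proof}

A \emph{wall} is the set of marks in a connected component of the graph formed by all marks and chords. If $W$ is a wall, then $W\cap\partial F$ is a union of $F$-equivalence classes, and those of odd size are matched in pairs by chords of $F$. So $|W\cap\partial F|$ is even. As $X$ is simply connected, every edge loop passes through $W$ an even number of times. Hence $W$ divides the vertices of $X$ into two parts, according to the parity of the number of marks of $W$ on a path from $1$.

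A \emph{wall path} of length $L$ is a sequence of distinct marks $x_0,\dots,x_L$ together with faces $F_1,\dots,F_L$, such that $x_{i-1}$ and $x_i$ are joined by a chord of $F_i$. For a path $\beta$ made of segments, let $E(\beta)$ be the set of edges that contain a segment of $\beta$.

\begin{lemma}\label{lem:path}
Consider a wall path of length $L\leq B$. Its faces are distinct. Moreover, if $\beta$ is a path from $x_0$ to $x_L$ with $|E(\beta)|\leq Bk$, then $F_1,\dots,F_L$ belong to a set of at most $N$ faces supported by $E(\beta)$.
\end{lemma}
\begin{proof}
We first prove the second statement, assuming that the faces are distinct. Choose a side $\sigma_i$ of the $i$-th chord. Then $\beta+\sum_i\sigma_i$ is a mod $2$ cycle of segments. It is therefore a sum of whole edges, at most $2Bk$ in number. So there is a set $Y$ of at most $2B/\theta$ faces with
\begin{equation}\label{eq:chain}
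\beta+\sum_{i=1}^L\sigma_i+\sum_{G\in Y}\partial G=0\pmod2.
\end{equation}
If $F_i\in Y$, remove it from $Y$ and replace $\sigma_i$ by the other side. This preserves \eqref{eq:chain}, so we may assume that no $F_i$ is in $Y$. Let
$$Z_0=Y\cup\{F_1,\dots,F_L\},\qquad Z=Z_0\cup Z_{F_1}\cup\dots\cup Z_{F_L},$$
so that $|Z|\leq B(1+3/\theta)\leq N$. We check that $Z$ is supported by $E(\beta)$.
\begin{itemize}
\item By \eqref{eq:chain}, every edge of a face $G\in Y$ lies in $E(\beta)$ or in another face of $Z_0$.
\item By \eqref{eq:chain}, every edge of $F_i$ containing a segment of $\sigma_i$ lies in $E(\beta)$ or in another face of $Z_0$. With Lemma \ref{lem:side}, this gives $h$ suitable edges of $F_i$.
\item A face of $Z_{F_i}$ has $h$ edges in $F_i$ or in other faces of $Z_{F_i}$.
\end{itemize}

Now suppose that $F_p=F_{p'}=F$ for some $p<p'$, with $p'-p$ minimal. A mark lies on at most one chord of $F$, so $p'>p+1$. The wall path from $x_p$ to $x_{p'-1}$ has distinct faces, none equal to $F$. Apply what we have just proved to it, with $\beta$ an arc of $\partial F$. The resulting set $Z$ is supported by $\partial F$, and hence so is $Z\setminus\{F\}$. Thus $F_{p+1},\dots,F_{p'-1}\in Z_F$. So $x_p$ and $x_{p'-1}$ are distinct $F$-equivalent terminals, which is impossible.
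\end{proof}

\subsection{Proof of Theorem \ref{thm:walls}}\label{sec:end}
Give each edge length $1/k$. By (W1), the Cayley graph is hyperbolic, with a constant depending only on $\theta$ (see \cite{Oll07}). Call a sequence $(x_i)$ of points a \emph{$\lambda$-quasigeodesic} if consecutive terms are at distance at most $1$ and
$$|i-i'|\leq\lambda(\dist(x_i,x_{i'})+1)\quad\text{for all }i,i'.$$
Let $\lambda=1+1/\theta$. By the local-to-global principle and the stability of quasigeodesics \cite[Chapter 3]{CDP}, there are $L_0,\lambda',K\geq1$, depending only on $\theta$, with the following properties.
\begin{itemize}
\item A sequence is a $\lambda'$-quasigeodesic if each of its stretches with at most $L_0$ steps is a $\lambda$-quasigeodesic.
\item If two finite $\lambda'$-quasigeodesics start within distance $1$ and end within distance $1$, then each term of one is within $K$ of a term of the other.
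\end{itemize}
Put $L_1=\lfloor(K+1)/\theta\rfloor+1$ and $B=L_0+\lambda'(L_1+K+3)+K+3$.

\emph{Step 1: wall paths are $\lambda'$-quasigeodesics.} Take a wall path of length $L\leq L_0$, and a geodesic $\beta$ joining its ends, of length $\Delta\leq L$. Then $|E(\beta)|\leq k(\Delta+1)\leq Bk$. Lemmas \ref{lem:path} and \ref{lem:support} give $L\leq(\Delta+1)/\theta$, as required.

\emph{Step 2: the sequence $y_i=a_1^{ik}$ is a $\lambda'$-quasigeodesic.} Suppose that $a_1$ has order at most $kL_0$. Then a subpath $\alpha$ of $\gamma$ is a non-zero mod $2$ cycle. It is the boundary of a non-empty set of at most $N$ faces. This set is supported by $\alpha$, contradicting Lemma \ref{lem:support}.

So for $L\leq L_0$, the subpath $\alpha$ of $\gamma$ from $y_i$ to $y_{i+L}$ has $kL$ distinct edges. Let $\beta$ be a geodesic with the same ends, of length $\Delta$. Then $\alpha+\beta$ is the boundary of a set $Y$ of at most $2L/\theta\leq N$ faces. As $Y$ is supported by $\beta\cup\alpha$, we have $|Y|\leq\Delta/\theta$. Each edge of $\alpha$ lies in $\beta$ or in a face of $Y$. Hence $kL\leq k\Delta+k|Y|$, and $L\leq\lambda\Delta$. This proves the claim, and shows that $\gamma$ is an embedded line.

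\emph{Step 3: each wall contains at most one mark of $\gamma$.} Otherwise there is a wall path $x_0,\dots,x_L$, with $L\geq1$, whose ends are on $\gamma$. Let $L'=\min\{L,L_1\}$. If $L'=L$, let $\beta$ be the constant path at $x_L$. If $L'<L$, Steps 1 and 2 give a path $\beta$ of length at most $K$ from $x_{L'}$ to a vertex of $\gamma$.

The end of $\beta$ is within $L_1+K$ of $x_0$. By Step 2, the arc of $\gamma$ between these two points lies in a subpath $\alpha$ with at most $k(\lambda'(L_1+K+3)+2)$ edges. This arc, followed by the reverse of $\beta$, joins $x_0$ to $x_{L'}$ and meets at most $Bk$ edges. By Lemmas \ref{lem:path} and \ref{lem:support},
$$L'\leq|E(\beta)|/(\theta k).$$
If $L'=L$, this says that $L\leq0$. If $L'<L$, it says that $L_1\leq(K+1)/\theta$. Both are false.

The partitions of $\Gamma$ defined by the walls form a $\Gamma$-invariant family, and finitely many separate any two elements. By Step 3, at least $p$ of them separate $1$ from $a_1^p$. Hence $\Gamma$ acts with unbounded orbits on the CAT(0) cube complex dual to this wall space \cite{CN}, and so it does not have Property (T) \cite{NR}.\qed

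\section{Estimates for random sets of relators}\label{sec:random}

We will twice use the following coupling. Suppose that the law of a random set $R_0\subseteq\C$ is invariant under all permutations of $\C$, and that a.a.s.\ $|R_0|\leq|R|$. By adding uniformly random words to $R_0$, we may then assume that a.a.s.\ $R_0\subseteq R$.

\subsection{Balanced sets of labellings}

\begin{lemma}\label{lem:balanced}
Fix $k\geq3$, $\eps>0$ and $d>d_k^+$. In the $k$-angular model at density $d$, an $\eps$-balanced set exists a.a.s.
\end{lemma}
\begin{proof}
Choose $D$ with $kd_k^+<D<\min\{kd,m\}$. Let $R_1,\dots,R_t$ be independent subsets of $S^k$, each containing each word independently with probability $\nu^{D-k}$. By the coupling, we may assume that the cyclically reduced words of $\bigcup_iR_i$ belong to $R$.

Let $w\in S^m$. The probability that $R_i$ contains a word beginning with $w$ is $p=(1+o(1))\nu^{D-m}$. If every $R_i$ does, choose one such word uniformly from each $R_i$. These $t$ words define a labelling of $\Theta$. Call a labelling \emph{good} if all $t$ cycles read cyclically reduced words, and put the labelling in $\mathcal F$ if it is good. Different words $w$ contribute independently.

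Let $\Omega$ be the set of all labellings, and let $\mu=p^t\nu^m$. Each good labelling belongs to $\mathcal F$ with probability $\mu/|\Omega|$. By \eqref{eq:dim}, $\mu\geq\nu^{j+\eta}$ for some fixed $\eta>0$ and all large $n$. The proportion of labellings that are not good is at most $tk/\nu$, and this remains true if the label of one edge is prescribed.

The number of labellings in $\mathcal F$ giving a fixed letter to a fixed edge is thus a sum of independent indicators, with mean $(1-o(1))\mu/\nu$. Since $\mu/\nu\geq\nu^\eta$, condition $i)$ follows from the Chernoff bounds.

For $ii)$, fix the two paths and put $\Lambda=\mu\nu^{-(m_1+m_2)/2}$. We have $\mathbb EM(u,u')=\mu\nu^{-m_1-m_2}(1-\xi(u,u'))$, where $0\leq\xi\leq1$ and $\xi$ has mean at most $tk/\nu$. Bounding the operator norm by the Frobenius norm,
$$\|\mathbb EM-\mu\nu^{-m_1-m_2}J\|\leq\Lambda\sqrt{tk/\nu}=o(\Lambda).$$
Next, $M=\sum_wM_w$, where the $M_w$ are independent and each is zero or a matrix unit. The matrix Bernstein inequality \cite[Theorem 1.6]{Tro} states that for independent centred $d_1\times d_2$ matrices $Q_w$ of norm at most $2$,
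$$\mathbb P\Big(\Big\|\sum Q_w\Big\|\geq x\Big)\leq(d_1+d_2)\exp\Big(\frac{-x^2/2}{V+2x/3}\Big),$$
where $V=\max\{\|\sum\mathbb EQ_wQ_w^T\|,\|\sum\mathbb EQ_w^TQ_w\|\}$. For $Q_w=M_w-\mathbb EM_w$, the number $V$ is at most the largest row or column sum of $\mathbb EM$, so $V\leq\mu\nu^{-\min\{m_1,m_2\}}$. Both $\Lambda$ and $\Lambda^2/V$ are then at least $\mu\nu^{-j}\geq\nu^\eta$. Taking $x=\eps\Lambda/2$ gives $ii)$ a.a.s.\ for these two paths. The number of pairs of paths depends only on $k$.
\end{proof}

\subsection{Cancellation between cyclic shifts}

\begin{lemma}\label{lem:shifts}
For each $n\geq2$ there is $C$ with the following property. Let $\rho=\lceil Cq^{k/4}/k\rceil$, and let $r_1,\dots,r_\rho$ be independent uniform elements of $\C$. Then the hypotheses of Lemma \ref{lem:long} hold a.a.s.\ as $k\to\infty$.
\end{lemma}
\begin{proof}
Implied constants may depend on $n$. Let $T$ be the $S\times S$ matrix with $T_{zz'}=0$ if $z'=z^{-1}$ and $T_{zz'}=1$ otherwise. It is symmetric, with eigenvalue $q$ on the constants and eigenvalues $\pm1$ on their complement. So the entries of $T^p$ are $q^p/\nu+O(1)$. The number of words in $\C$ that read a given reduced word of length $L$ at a given cyclic position is an entry of $T^{k-L+1}$, and $|\C|=\operatorname{tr}T^k$. Hence:
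\begin{itemize}
\item[$(*)$] for $L\leq3k/4$, the law of a cyclic subword of $r_p$ of length $L$ is within a factor $1+O(q^{-k/4})$ of the uniform law on reduced words.
\end{itemize}
The first hypothesis of Lemma \ref{lem:long} follows from $(*)$ and Chebyshev's inequality, as the $r_p$ are independent and $\rho\to\infty$. For the second, let
$$c=\frac{1-q^{-1/8}}{20n},\qquad \eps_i=c\,q^{(i-k/2)/8},\qquad C=\frac{4096\,nq}{c^2}.$$
Then $\sum_{i\leq k/2}\eps_i\leq1/(20n)$, so it suffices to show that a.a.s.\ $\sigma_i\leq\eps_i$ for all $i$.

Fix $i$, $x$ and $y$. Divide $\mathbb Z/k$ into eight intervals of size at most $k/8+1$, and let $I$ be one of them. The terms $x(u_{p,s})(Py)(u'_{p,s})$ with $s\in I$ depend only on a cyclic subword of $r_p$ of length $|I|+i+1\leq3k/4$.

Suppose for a moment that these $\rho$ subwords are independent uniform reduced words. Reveal them one after another, letter by letter. The term with index $(p,s)$ is determined when $r_p(s+i)$ is revealed. The word $u_{p,s}$ is known before then, so by the definition of $P$ the term has conditional mean zero. The terms are therefore martingale differences bounded by $2$. By Azuma's inequality, their sum exceeds $\rho k\eps_i/8$ with probability at most $\exp(-\rho k\eps_i^2/512)$. By $(*)$, passing to the true law multiplies this probability by at most $(1+O(q^{-k/4}))^\rho$, which is less than $2$ for large $k$.

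There are at most $\exp(4nq\cdot q^{i/2})$ pairs $(x,y)$, while $\rho k\eps_i^2/512\geq8nq\cdot q^{i/4+k/8}$. Since $i/2\leq i/4+k/8$, we obtain
$$\mathbb P(\sigma_i>\eps_i)\leq16\exp(-4nq\cdot q^{k/8}).$$
The sum of these probabilities over $i\leq k/2$ tends to $0$.
\end{proof}

\subsection{Small complexes}
We need a version of the counting argument of Gromov and Ollivier \cite{Gro,Oll05} for complexes that need not be planar (compare \cite{OdrNP}), with some edges required to carry the letter $a_1$.

Let $Y$ be a finite $2$-complex with $|Y|$ faces, with a combinatorial map to the presentation complex. Suppose that some of its edges labelled $a_1$ are \emph{pinned}. An \emph{incidence} is a pair consisting of a face and a position in its relator; it lies on an edge of $Y$. We call $Y$ \emph{reduced} if two distinct incidences on one edge never have both the same relator and the same position. Reduced van Kampen diagrams and subcomplexes of $X$ are reduced in this sense. Let $\kappa(Y)$ be $\sum_e(\deg e-1)$ plus the number of pinned edges, counting only edges that lie in a face.

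The \emph{pattern} of $Y$ records:
\begin{itemize}
\item which faces carry the same relator;
\item which pairs of incidences lie on a common edge, and whether they cross it in the same direction;
\item which incidences lie on pinned edges, and in which direction.
\end{itemize}
It determines $|Y|$, $\kappa(Y)$, and whether $Y$ is reduced.

\begin{lemma}\label{lem:count}
Let $\Gamma\sim\Gamma(n,k,d)$, $D=kd$ and $\eps>0$. A given reduced pattern with $f$ faces and $\kappa>(D+\eps)f$ occurs with probability at most $2^fq^{-\eps}$.
\end{lemma}
\begin{proof}
Number the distinct relators $r_1,r_2,\dots$ of the pattern so that their multiplicities satisfy $f_1\geq f_2\geq\cdots$. Order the incidences on each edge lexicographically, by relator and then position. There are no ties, as the pattern is reduced. Call an incidence \emph{bound} if its edge is pinned or if it is not the first on its edge. There are $\kappa$ bound incidences.

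Let $\kappa_l$ be the number of positions at which some face carrying $r_l$ has a bound incidence. Then $\sum_lf_l(\kappa_l-D)\geq\kappa-Df>\eps f_1$. By Abel summation, there is an $i$ with $\sum_{l\leq i}(\kappa_l-D)>\eps$.

Write out $r_1,\dots,r_i$ letter by letter. At $\kappa_1+\dots+\kappa_i$ positions the letter is determined by the pattern and the earlier letters. Elsewhere there are at most $q$ choices, or $q+1\leq4q/3$ at the start of a word. Since $|\C|\geq\frac23q^k$, any $i$ distinct words all belong to $R$ with probability at most $(\frac32q^{D-k})^i$. So the pattern occurs with probability at most $2^iq^{\sum_{l\leq i}(D-\kappa_l)}\leq2^fq^{-\eps}$.
\end{proof}

\section{Property (T) in random groups}\label{sec:proofs}

We use two results of Ollivier. The first is the local-to-global principle \cite[Theorem 60]{Oll05}. For $c,c'>0$ there is $N_0$ such that, for relators of length $k$, if every reduced van Kampen diagram $Y$ with at most $N_0$ faces satisfies $|\partial Y|\geq ck|Y|$, then every reduced diagram satisfies $|\partial Y|\geq(c-c')k|Y|$. The second is the isoperimetric inequality \cite{Oll07}. In the density model at $d<1/2$, for each $c'>0$, a.a.s.\ every reduced diagram satisfies $|\partial Y|\geq(1-2d-c')k|Y|$.

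\begin{proof}[Proof of Theorem \ref{thm:A}]
Part $i)$ follows from Lemmas \ref{lem:short} and \ref{lem:balanced}.

For $ii)$, we have $D=kd<h/2$. Put $\eps=(h-2D)/4$ and $\theta=\min\{2\eps,1\}/k$. As $k$ is fixed, the number of patterns with a given number of faces does not depend on $n$. So by Lemma \ref{lem:count}, for any fixed $N'$, a.a.s.\ every reduced complex with at most $N'$ faces satisfies $\kappa(Y)\leq(D+\eps)|Y|$. Apply this to a set $Z$ of faces of $X$, with the edges of $\alpha$ pinned. Since $2(D+\eps)=h-2\eps\leq h-\theta k$, we obtain (W2).

A reduced diagram with at most $N'$ faces and no pinned edges satisfies
$$|\partial Y|\geq k|Y|-2\kappa(Y)\geq(k-h+2\eps)|Y|.$$
Taking $N'$ large, the local-to-global principle gives $|\partial Y|\geq(k-h+\eps)|Y|$ for all reduced diagrams. As $k-h\geq1\geq\theta k$, this is the area bound in (W1).

Finally, consider a non-empty cyclically reduced word that is trivial in $\Gamma$. If its reduced diagram has one face, the word has length $k$. Otherwise its length exceeds $2(k-h)\geq\lfloor k/2\rfloor$. So no non-empty cyclic subword of a relator of length at most $k/2$ is trivial, and the boundaries of faces are embedded. Theorem \ref{thm:walls} now applies.
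\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
For $i)$, take $C$ and $r_1,\dots,r_\rho$ as in Lemma \ref{lem:shifts}. By the coupling in Section \ref{sec:random}, we may assume that all $r_p$ belong to $R$. Lemma \ref{lem:long} then gives Property (T) a.a.s. If $d\geq1/4$, then $\lfloor q^{kd}\rfloor\geq\rho$ for large $k$.

For $ii)$, put $D=kd$, $\theta=(1-4d)/4$, $\eps=\theta k/2$ and $N=N(\theta)$. By the isoperimetric inequality, a.a.s.\ every reduced diagram satisfies $|\partial Y|\geq k|Y|/2$. Arguing as above, every homotopically non-trivial loop in the Cayley graph has length at least $k$. This proves (W1).

Let $F$ be a face, and let $\beta$ be a non-backtracking edge path of length at most $Nk$. Consider the maximal subpaths of $\beta$ made of edges of $\partial F$. The part of $\beta$ between two consecutive ones forms a non-trivial loop with an arc of $\partial F$ of length at most $k/2$, and so has length at least $k/2$. Hence there are at most $2N+1$ such subpaths. Each is described by its starting positions in $\beta$ and in $\partial F$, its length, and its direction.

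Now let $Z$ and $\alpha$ be as in (W2), and pin the edges of $\alpha$. Apply the last paragraph with $F\in Z$, and with $\beta$ equal to $\alpha$ or to the boundary of another face of $Z$. It shows that the pattern of $Z$ belongs to a list of $k^{O(1)}$ patterns that does not depend on $R$. Since $q^{-\eps}$ is exponentially small in $k$, Lemma \ref{lem:count} shows that a.a.s., for all such $Z$ and $\alpha$,
$$2\kappa(Z,\alpha)\leq2(D+\eps)|Z|=(k/2-\theta k)|Z|\leq(h-\theta k)|Z|.$$
This is (W2), and Theorem \ref{thm:walls} completes the proof.
\end{proof}

\end{document}
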